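\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
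\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\numberwithin{equation}{section}

\begin{document}

\title[Stable entanglement of vortices]{Stable entanglement of vortices\\ in type II superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nelson's picture of an entangled vortex state requires that braided vortex lines can persist without cutting through each other. We prove that the Ginzburg--Landau equations have such states in every type~II superconductor. Any non-split braid is isotopic to the whole vortex set of a periodic solution in~$\RR^3$, with no boundary, pinning or applied field, and any braid at all is realized in a large periodic box. These solutions have full amplitude, are local minimizers of the energy, and are protected by an energy barrier that does not depend on how the lines are braided.
\end{abstract}

\maketitle

\section{Introduction}

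In a type~II superconductor the magnetic field is carried by thin tubes of quantized flux, the Abrikosov vortices, whose equilibria are described by the {\em Ginzburg--Landau equations}~\cite{survey,JT}. With the penetration depth as the unit of length, these read
\begin{equation}\label{GL}
\nabla_A\cdot\nabla_A\Psi=\ka^2(|\Psi|^2-1)\Psi\,,\qquad \curl\curl A=\Imag(\bar\Psi\nabla_A\Psi)\,,
\end{equation}
where $\nabla_A:=\nabla-iA$. The complex function $\Psi$ is the order parameter, $B:=\curl A$ is the magnetic field, and the material is of type~II when $\ka>1/\sqrt2$. Solutions are the critical points of the energy
\[
\cE(\Psi,A):=\frac12\int\Big(|\nabla_A\Psi|^2+|B|^2+\frac{\ka^2}2(1-|\Psi|^2)^2\Big)\,,
\]
and their vortex lines are the components of the zero set $Z_\Psi:=\Psi^{-1}(0)$. The basic example is the straight vortex $\Psi=f(r)e^{i\theta}$, whose modulus~$f$ increases from~$0$ on the axis to~$1$ at infinity.

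Nelson~\cite{Nelson} suggested in 1988 that vortex lines may wind around each other like the polymers in a melt, and a large number of long-lived entangled states would lead to glassy behavior~\cite{OR}. However, vortex lines are under tension and, unlike polymers, they can cut and reconnect. An entangled state can therefore last only if it is protected by an energy barrier. The existence of this barrier has been studied with simplified models and numerics, and the answers depend on the regime. Dodgson and Moore~\cite{DM} found no stable braids of two or three lines in the lowest Landau level approximation, Sch\"onenberger, Geshkenbein and Blatter~\cite{SGB} found a metastable twisted triplet, and in the elastic string model of Olson Reichhardt and Hastings~\cite{RH} a twisted pair collapses if it is wound too tightly.

On the rigorous side, Enciso and Peralta-Salas~\cite{EP} proved that any braid in a cylinder can be realized, up to a small deformation, as part of the vortex set of a solution to~\eqref{GL}. Their solutions are small perturbations of the normal state $\Psi=0$, may have additional vortex lines, and are not claimed to be stable. They pose the case of a large order parameter as an open problem. For the equation without magnetic field, D\'avila, del Pino, Medina and Rodiac~\cite{DDMR} constructed entire solutions whose vortices are symmetric helices, guided by the reduction of nearly parallel filaments to a logarithmic $n$-body problem~\cite{DK,CJ}. Local and global minimizers with vortex lines are known for large~$\ka$ when the lines are held in place by the shape of the sample or by an applied field~\cite{MSZ,JMS,RSS}. As far as we know, no solution of full amplitude, stable or not, has been shown to realize a general braid.

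In this paper we show that entangled vortices can be metastable, that they need no external agent for this, and that they can form arbitrary braids. We use periodic boundary conditions along the lines, as is customary in this problem. Thus we work on
\[
M:=\Si\times(\RR/T\ZZ)\,,\qquad \Si:=\RR^2/\Lambda\,,
\]
with points $(x,t)$, where either $\Lambda=\{0\}$ or $\Lambda$ is a lattice of rank two. We denote by~$\rho$ the length of the shortest nonzero vector of~$\Lambda$, with $\rho:=\infty$ if $\Si$ is the plane.

A {\em configuration}\/ $(\Psi,A)$ on~$M$ consists of a section and a unitary connection, of class $H^1_\loc$, of a Hermitian line bundle. When $\Si=\RR^2$ this is just a $T$-periodic pair of fields on~$\RR^3$. When $\Si$ is a torus it is a pair that is periodic up to gauge transformations, as in Abrikosov's theory, and it models a bulk sample with a fixed mean magnetic field. The energy is computed over~$M$. Configurations of the same bundle are compared in the norm
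\[
\|(\phi,\al)\|_*:=\sup_t\|(\phi,\al)(\cdot,t)\|_{L^2(\Si)}\,,
\]
which is weaker than the $H^1(M)$ norm. For a set $z=\{z_1,\dots,z_n\}$ of $n$ distinct points of~$\Si$, let $Y(z)\subset\RR^2$ be its preimage and let $d(z)$ be the smallest distance between two points of~$Y(z)$. Note that $d(z)\leq\rho$.

\begin{definition}
A {\em braid}\/ with $n$ strands in~$M$ is the graph of a smooth $T$-periodic loop $z(t)$ of sets of $n$ distinct points of~$\Si$. Two braids are {\em isotopic}\/ if these loops are homotopic. A braid is {\em $\eta$-dilute}\/ if $T\geq1/\eta$ and
\[
|\dot z_j(t)|\leq\eta\,,\qquad d(z(t))\geq1/\eta
\]
for all $j$ and~$t$. When $\Si=\RR^2$, a braid is {\em split}\/ if it is isotopic to one that avoids a vertical plane and has strands on both sides of it.
\end{definition}

Our main result asserts that a dilute braid relaxes to an equilibrium without changing its topology.

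\begin{theorem}\label{T.main}
Let $\ka>1/\sqrt2$, $n\geq2$ and $\ep>0$. There are positive constants $c_0=c_0(\ka,n)$ and $\eta=\eta(\ka,n,\ep)$ with the following property. Let $L$ be any $\eta$-dilute braid with $n$ strands in~$M$, which we assume is not split if $\Si=\RR^2$. Then the Ginzburg--Landau equations have a smooth solution $(\Psi,A)$ on~$M$, of finite energy, such that:
\begin{enumerate}
\item The whole vortex set $Z_\Psi$ is an $\ep$-dilute braid isotopic to~$L$. On each horizontal slice, the zeros of~$\Psi$ are nondegenerate and have degree one.
\item If $r$ denotes the horizontal distance to~$Z_\Psi$, then
\[
(1-\ep)f(r)\leq|\Psi|\leq(1+\ep)f(r)\quad\text{on }M\,.
\]
\item The solution is metastable. That is, $\cE(\Psi',A')\geq\cE(\Psi,A)$ whenever $\|(\Psi',A')-(\Psi,A)\|_*\leq c_0$, and any $\|\cdot\|_*$-continuous path from $(\Psi,A)$ to a configuration of lower energy passes through one of energy at least $\cE(\Psi,A)+c_0$.
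\end{enumerate}
\end{theorem}

Every isotopy class of braids has dilute representatives if the box is large enough. Since $\eta$ and $c_0$ do not depend on the length of the braid, one can prescribe a fixed density of crossings, and this produces exponentially many metastable states.

\begin{corollary}\label{C.braids}
Let $\ka>1/\sqrt2$ and $n\geq2$. There is $T_0>0$ such that any non-split braid with $n$ strands, given by a word of length $N\geq1$ in the standard generators of the braid group, is isotopic to the vortex set of a metastable $T$-periodic solution in~$\RR^3$ for every $T\geq T_0N$. If $\Si$ is a torus with $\rho\geq T_0$, the same holds on~$M$ for every word, split or not.

If $n\geq3$, there is $c>0$ such that, for all large~$T$, there are at least $e^{cT}$ metastable $T$-periodic solutions in~$\RR^3$ whose vortex sets are pairwise non-isotopic braids with $n$ strands.
\end{corollary}

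The uniformity also allows us to let the period tend to infinity, which shows that stable entanglement is not an artifact of the periodic boundary conditions.

\begin{corollary}\label{C.stable}
For every $\ka>1/\sqrt2$ there is a smooth solution to~\eqref{GL} in~$\RR^3$, with energy $O(R)$ in the ball of radius~$R$, whose second variation is nonnegative on all compactly supported perturbations and whose vortex set consists of two lines that wind around each other infinitely many times.
\end{corollary}

Let us comment on these statements. First, the hypothesis on~$\ka$ cannot be relaxed to $\ka\geq1/\sqrt2$. At the critical value, Badran~\cite{Badran} has proved that all stable solutions in~$\RR^3$ with linear energy growth are two-dimensional, and there are no periodic entangled solutions of finite energy, stable or not (Remark~\ref{R.sharp}). Second, being non-split is a mild restriction. By Alexander's theorem~\cite{KT}, every knot and every non-split link is the closure of a non-split braid, and any braid becomes non-split if one adds a strand that winds around all the others. Third, Theorem~\ref{T.main} addresses the large amplitude problem of~\cite{EP} in a form that differs from the small amplitude theorem there. We control the whole vortex set and obtain stability, but we prescribe the isotopy class of the braid instead of its position, and our strands are graphs over the vertical axis. Finally, our constants depend on~$n$, and we make no claim about thermal equilibrium.

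The proof treats the vertical coordinate as time, as in Nelson's analogy between vortices and world lines. The energy is then the action of a mechanical system whose potential is the planar Ginzburg--Landau energy. We minimize this action in a braid class, an idea used by Gordon~\cite{Gordon} and Montgomery~\cite{Mont} for particles with strong forces; the tied classes of those papers play the role of our non-split braids. Unlike in their setting, collisions of vortices have a finite cost, so the topology could be lost in the minimization. We therefore confine the slices to a neighborhood of the configurations of widely separated vortices. The heart of the proof is a surgery argument showing that this constraint is never active, no matter how long the braid is. The planar estimates we need are variants of those of Gustafson and Sigal~\cite{GS06}, and rest on their theorem on the stability of the straight vortex~\cite{GS00}.

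Theorem~\ref{T.main} is proved in Section~\ref{S.proof}, except for the planar estimates of Proposition~\ref{P.planar}, which we establish in Section~\ref{S.planar}. The corollaries are derived in Section~\ref{S.cor}.

\section{Proof of the theorem}\label{S.proof}

We proceed in five steps. The first describes the planar energy near $n$ distant vortices, and the second solves a constrained minimization problem. The surgery is carried out in Step~3. In Step~4 we deduce that the minimizer is a metastable solution, and in Step~5 we determine its zero set. The letter $C$ stands for positive constants that depend only on $\ka$ and~$n$. In particular, they do not depend on $\Si$, $T$ or~$L$.

\subsection*{Step 1: Planar configurations near $n$ distant vortices}

Fix a Hermitian line bundle over~$\Si$, which is trivial if $\Si=\RR^2$ and has degree~$n$ otherwise. A {\em planar configuration}\/ $u=(\psi,a)$ consists of a section and a connection of class~$L^2_\loc$. Its energy is
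\[
E(u):=\frac12\int_\Si\Big(|\nabla_a\psi|^2+(\curl a)^2+\frac{\ka^2}2(1-|\psi|^2)^2\Big)\,,
\]
understood as $+\infty$ unless the distributions $\nabla_a\psi$, $\curl a$ and $1-|\psi|^2$ are in~$L^2$. Gauge transformations are the maps $g\in H^1_\loc(\Si,S^1)$, acting by $g\cdot u:=(g\psi,a-i\bar g\nabla g)$. Since the form $i\bar g\nabla g$ is closed, one can write $g=g_0e^{i\chi}$ with $g_0$ smooth and $\chi\in H^1_\loc$, and $g_0=1$ if $\Si=\RR^2$. We write $u\sim u'$ for gauge equivalent configurations and $\|\cdot\|$ for the norm of $L^2(\Si)$, and we define the pseudodistance
\[
\dist(u,u'):=\inf_g\|g\cdot u-u'\|\,.
\]

\begin{lemma}\label{L.lsc}
If $u_k\to u$ and $u_k'\to u'$ weakly in $L^2_\loc$, then
\[
E(u)\leq\liminf E(u_k)\,,\qquad \dist(u,u')\leq\liminf\dist(u_k,u_k')\,.
\]
Moreover, the infimum that defines $\dist(u,u')$ is attained when it is finite.
\end{lemma}

\begin{proof}
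If $E(u_k)$ is bounded, then $\psi_k$ is bounded in $L^4_\loc$ and, in a local trivialization, $\nabla\psi_k=\nabla_{a_k}\psi_k+ia_k\psi_k$ is bounded in $L^{4/3}_\loc$. Hence $\psi_k\to\psi$ strongly in $L^2_\loc$ and $\nabla_{a_k}\psi_k\to\nabla_a\psi$ as distributions, which gives the first inequality. If $\|g_k\cdot u_k-u_k'\|$ is bounded, then $g_k$ is bounded in $H^1_\loc$. A subsequence converges weakly and almost everywhere to some~$g$, and then $g_k\cdot u_k\to g\cdot u$ weakly in $L^2_\loc$. This proves the remaining assertions.
\end{proof}

Let $(\psi_0,a_0)=(f(r)e^{i\theta},\beta(r)\nabla\theta)$ be the vortex of degree one in~$\RR^2$, whose properties are recalled in Section~\ref{S.planar}. We denote its energy by~$E_0$, and we set $b_0:=\curl a_0$ and $Q_0:=\nabla\theta-a_0$. The functions $1-f$, $b_0$ and~$Q_0$ decay exponentially. A subscript $y$ indicates that the center of the vortex has been translated to~$y$. For a set $z$ of $n$ points with $d(z)\geq1$, we consider the superposition
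\[
v_z:=\Big(\prod_{y\in Y(z)}\psi_y\,,\ \sum_{y\in Y(z)}a_y\Big)\,.
\]
If $\Si$ is a torus, this formula is understood up to gauge. Namely, on any disk we replace each vortex centered outside the disk by the equivalent pair $(f_y,-Q_y)$. The product and the sum then converge, and these local expressions patch into a smooth section and connection of a bundle of degree~$n$. This defines $v_z$ up to a smooth gauge transformation.

Letting $z$ vary and pulling back each vortex by the map $(x,z)\mapsto x-y$, the same recipe defines a smooth section and connection over the product of~$\Si$ and the space of $n$-tuples of points. Parallel transport along an $H^1$ curve $z(t)$ then gives a family $q(t)\sim v_{z(t)}$ whose derivative is, up to a phase in the first component,
\[
\dot q=-\sum_{y}\Big(\dot y\cdot\nabla_{a_y}\psi_y\prod_{y'\neq y}\psi_{y'}\,,\ b_y\,\dot y^\perp\Big)\,,\qquad y^\perp:=(-y_2,y_1)\,.
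\]
We call $q$ the {\em lift}\/ of~$z(t)$. By the exponential decay of the vortex,
\begin{equation}\label{lift}
\|\dot q\|\leq C|\dot z|\,.
\end{equation}
In particular, $\dist(v_z,v_{z'})\leq C|z-z'|$ when $z'$ is close to~$z$.

To locate the vortices of a rough configuration we use its magnetic field. Fix a radial, nonincreasing, nonzero function $\zeta\in C^\infty_c(\RR^2)$ supported in the unit disk, and let $h_u:=\zeta*\curl a$. This function is gauge invariant, and
\begin{equation}\label{hu}
\|h_u-h_{u'}\|_{C^2}\leq C\dist(u,u')\,.
\end{equation}
Set $\om(z):=d(z)^{-1/2}e^{-d(z)}$. Given a small $\de>0$, let $\cU$ be the set of planar configurations~$u$ for which there is a set~$z$ of $n$ points, called a {\em center}\/ of~$u$, such that
\begin{equation}\label{center}
\nabla(h_u-h_{v_z})(z_j)=0\ \text{ for all }j\,,\qquad m(u):=\dist(u,v_z)+\om(z)^{1/2}\leq\de\,.
\end{equation}
Observe that this forces $d(z)$ to be large, and that $z$ is a center of~$v_z$ whenever $\om(z)\leq\de^2$. Finally, put
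\[
V(u):=E(u)-nE_0\,.
\]
For a perturbation $\xi=(\phi,\al)$ of $v_z=(\psi,a)$, we use the covariant norm $\|\xi\|_{H^1}^2:=\|\xi\|^2+\|\nabla_a\phi\|^2+\|\nabla\al\|^2$.

\begin{proposition}\label{P.planar}
There are $\de,\de'>0$, depending only on $\ka$ and~$n$, such that:
\begin{enumerate}
\item Each $u\in\cU$ has a unique center $z(u)$. If $u,u'\in\cU$ and $\dist(u,u')\leq\de'$, then, with a suitable labeling of the points,
\[
|z(u)-z(u')|+|m(u)-m(u')|\leq C\dist(u,u')\leq1\,.
\]
\item If $u\in\cU$, $m(u)\leq\de/2$ and $\dist(u,u')\leq\de'$, then $u'\in\cU$.
\item If $u\in\cU$ has finite energy and center~$z$, then $u\sim v_z+\xi$ for some $\xi\in H^1$ with $\|\xi\|=\dist(u,v_z)$. For all $s\in[0,1]$, the configuration $v_z+s\xi$ belongs to~$\cU$, has center~$z$, and satisfies
\[
C^{-1}\big(\om(z)+s^2\|\xi\|^2_{H^1}\big)\leq V(v_z+s\xi)\leq C\big(\om(z)+s^2\|\xi\|^2_{H^1}\big)\,.
\]
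\end{enumerate}
\end{proposition}

We postpone the proof to Section~\ref{S.planar}. The lower bound in the last item expresses that type~II vortices repel each other. It implies that
\begin{equation}\label{Vm}
V(u)\geq C^{-1}m(u)^2>0\quad\text{for all }u\in\cU\,.
\end{equation}

\subsection*{Step 2: A constrained minimization problem}

A {\em path}\/ on a compact interval~$I$ is a family of planar configurations such that $q-q(t_0)\in H^1(I,L^2)$ for some $t_0\in I$. Its {\em action}\/ is
\[
S(q,I):=\int_I\Big(\frac12\|\dot q\|^2+V(q)\Big)\,dt\,.
\]
Applying a fixed gauge transformation to a path does not change its action. We can therefore concatenate two paths whenever the final point of the first is gauge equivalent to the initial point of the second. A {\em cycle}\/ of period~$T$ is a path on $[0,T]$ with $q(T)=g\cdot q(0)$ for some~$g$. We extend it to~$\RR$ by setting $q(t+T):=g\cdot q(t)$, and we write $S(q):=S(q,[0,T])$.

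Cycles are configurations on~$M$ written in the gauge $A_3=0$. Indeed, take a configuration of finite energy, whose bundle has degree~$n$ on the slices if $\Si$ is a torus. The gauge transformation $\exp(-i\int_0^tA_3)$ turns its slices into a cycle~$q$ with $|\dot q|^2=|(\pd_t-iA_3)\Psi|^2+B_1^2+B_2^2$, so
\begin{equation}\label{ES}
\cE(\Psi,A)=nE_0T+S(q)\,.
\end{equation}
The cycles of two configurations satisfy
\begin{equation}\label{star}
\dist(q(t),q'(t))\leq\|(\Psi,A)-(\Psi',A')\|_*\quad\text{for all }t\,.
\end{equation}

Conversely, given a cycle of finite action, write $g=g_0e^{i\chi}$. The slices $e^{-it\chi/T}\cdot q(t)$, together with $A_3:=-\chi/T$, define a section and a connection of the bundle over~$M$ with transition function~$g_0$. They satisfy~\eqref{ES}, but a priori they are only in $L^2_\loc$. To improve this, cover $M$ by a locally finite family of balls. On each ball choose $\chi_k\in H^1$ so that $A+\nabla\chi_k$ is in Coulomb gauge, that is, divergence-free and tangent to the boundary. In this gauge $A\in H^1$, and then $\Psi\in H^1$ because $\Psi\in L^4$. The differences $\chi_k-\chi_l$ are smooth by elliptic regularity. Gluing the functions $\chi_k$ with a partition of unity, we obtain a global gauge in which $(\Psi,A)$ is locally as regular as it is in Coulomb gauge. The cycle of this configuration is gauge equivalent to $q(t)$ for almost every~$t$ by Fubini's theorem, and hence for every~$t$ by continuity and Lemma~\ref{L.lsc}.

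Suppose now that a cycle takes values in~$\cU$. By Proposition~\ref{P.planar}, its centers $z(t):=z(q(t))$ form an $H^1$ loop, and $m(t):=m(q(t))$ is of class~$H^1$, with
\begin{equation}\label{zdot}
|\dot z|+|\dot m|\leq C\|\dot q\|\,.
\end{equation}
Together with~\eqref{Vm}, this gives $m^2+|\frac d{dt}m^2|\leq C(\frac12\|\dot q\|^2+V(q))$. Hence there is a constant $C_1$ such that
\begin{equation}\label{msup}
m(t_0)^2\leq C_1\,S(q,[t_0-1,t_0+1])\quad\text{for all }t_0\,.
\end{equation}

Let $\cP$ be the set of cycles of period~$T$ and finite action that take values in~$\cU$ and whose loop of centers is homotopic to~$L$, and let
\[
S_*:=\inf_{q\in\cP}S(q)\,.
\]
For small~$\eta$ the lift of~$L$ belongs to~$\cP$. By~\eqref{lift} and Proposition~\ref{P.planar}, it follows that
\begin{equation}\label{upper}
S_*\leq C(\eta^2+e^{-1/\eta})T\leq C\eta^2T\,.
\end{equation}

\begin{lemma}\label{L.exist}
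The infimum $S_*$ is attained.
\end{lemma}

\begin{proof}
Let $q_k$ be a minimizing sequence, with centers $z^k(t)$. By~\eqref{zdot} and the positivity of~$V$, the derivatives $\dot z^k$ are bounded in $L^2(0,T)$. If $\Si=\RR^2$, no vertical plane can separate the graph of~$z^k$, because $L$ is not split. The projection of this graph on each horizontal axis is therefore an interval, of length at most $\sum_j\int_0^T|\dot z_j^k|$. So, after a horizontal translation, the loops $z^k$ are uniformly bounded. This is automatic if $\Si$ is a torus. In both cases, a subsequence converges uniformly to a loop $z(t)$ with $\om(z(t))\leq\de^2$, which is homotopic to~$L$.

Since $\dist(q_k(0),v_{z(0)})$ is bounded, after applying a gauge transformation to each~$q_k$ we can assume that $q_k-v_{z(0)}$ is bounded in $H^1((0,T),L^2)$. Passing to a subsequence, we get a path~$q$ such that $\dot q_k\to\dot q$ weakly and $q_k(t)-q(t)\to0$ weakly in~$L^2$ for every~$t$. Lemma~\ref{L.lsc} shows that $q(T)\sim q(0)$ and that $\dist(q(t),v_{z(t)})+\om(z(t))^{1/2}\leq\de$. As $h_{q_k(t)}\to h_{q(t)}$ in $C^1_\loc$, the first condition in~\eqref{center} also passes to the limit. Finally, Lemma~\ref{L.lsc} and Fatou's lemma give $S(q)\leq S_*$. Thus $q\in\cP$ is a minimizer.
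\end{proof}

\subsection*{Step 3: The action does not concentrate}

For a long braid, the total action $S_*$ is large, and only its mean value is controlled by~\eqref{upper}. The key point is that this is enough to bound the action on every interval of unit size.

\begin{lemma}\label{L.surgery}
For each $\nu>0$ there is $\la>0$, depending only on $\nu$, $\ka$ and~$n$, with the following property. If $T\geq1/\la$ and $\rho\geq1/\la$, then any $q\in\cP$ with $S(q)\leq\la T$ satisfies
\[
S(q,[t_0-1,t_0+1])\leq2\big(S(q)-S_*\big)+\nu\quad\text{for all }t_0\,.
\]
\end{lemma}

\begin{proof}
We shall modify $q$ near~$t_0$ by pushing the vortices apart, which reduces the potential term, and by braiding them more slowly, which reduces the kinetic term. The extra time that this takes is cheap, because the mean action is small. We use three parameters, which are fixed in this order: a large~$K$, a small $\gamma\in(0,1)$, and $\la\ll\gamma$.

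We begin with the map that separates the vortices. If $\Si=\RR^2$, let $\varphi:=1$. Otherwise, let $\varphi:[0,\infty)\to[0,1]$ be a smooth function that equals~$1$ on $[0,\rho/4]$, vanishes on $[\rho/3,\infty)$ and satisfies $|\varphi'|\leq C/\rho$. Put $G(x):=\varphi(|x|)\,x/|x|$ and
\[
X(y):=\sum_{y'\in Y(z)\setminus\{y\}}G(y-y')\,,\qquad y\in Y(z)\,.
\]
The sum has at most $n-1$ nonzero terms and is $\Lambda$-periodic in~$y$. Let $z^s$ be the set of points obtained by moving each $y$ to $y+sX(y)$.

The field $G$ is the gradient of a function that becomes convex after adding $C|x|^2/\rho$. Thus $(G(x)-G(x'))\cdot(x-x')\geq-C|x-x'|^2/\rho$. It follows that two points $y,y'\in Y(z)$ at a distance $r\leq\rho/4$ satisfy
\[
(X(y)-X(y'))\cdot(y-y')\geq2r-Cr^2/\rho\,.
\]
Hence there is $c_1=c_1(n)>0$ such that, if $r\leq c_1\rho$, the distance between the displaced points is at least $r+s$. For $0\leq s\leq K$, any other two points stay at a distance at least $c_1\rho-2nK$. Since $\rho\geq1/\la$, we conclude that, for small~$\la$,
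\begin{equation}\label{push}
\om(z^s)\leq\max\{e^{-s}\om(z),\la\}\qquad\text{if }0\leq s\leq K\text{ and }\om(z)\leq\de^2\,.
\end{equation}
In particular, $v_{z^s}\in\cU$ if $\la\leq\de^2$. Moreover, $DG$ is bounded outside the unit disk, so the differential of the map $z\mapsto z^K$ is bounded by $C(1+K)$.

Next we choose the interval where the surgery takes place. The set $\{t:V(q(t))\leq\gamma\}$ is closed by Lemma~\ref{L.lsc}. If $\la\leq\gamma/4$, its complement has measure at most $T/4$ in each period. Let $t_+$ be its first point in $[t_0+1,\infty)$, let $t_-$ be its last point in $(-\infty,t_0-1]$, and put $I:=[t_-,t_+]$. Then
\begin{equation}\label{window}
|I|<T\,,\qquad |I|\leq2+S(q,I)/\gamma\,.
\end{equation}
By Proposition~\ref{P.planar}, we have $q(t_\pm)\sim v_{z_\pm}+\xi_\pm$, where $z_\pm:=z(t_\pm)$ and $\om(z_\pm)+\|\xi_\pm\|_{H^1}^2\leq C\gamma$.

We now replace $q|_I$ by the concatenation of five paths. The middle one is the lift of the curve $z(t)^K$, $t\in I$, traversed $e^{K/2}$ times more slowly. By \eqref{lift}, \eqref{Vm}, \eqref{zdot} and~\eqref{push}, its action is at most
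\begin{multline*}
C(1+K)^2e^{-K/2}\int_I\|\dot q\|^2\,dt+Ce^{K/2}\int_I\big(e^{-K}\om(z(t))+\la\big)\,dt\\
\leq C(1+K)^2e^{-K/2}S(q,I)+Ce^{K/2}\la|I|\,.
\end{multline*}
We fix $K$ so that the first term on the right is at most $\frac14S(q,I)$. From now on, $K$ is absorbed in the constants~$C$.

The other four paths join the middle one to $q(t_-)$ and $q(t_+)$. At the left end, we first go from $v_{z_-}+\xi_-$ to $v_{z_-}$ along a straight segment in unit time. By Proposition~\ref{P.planar}, this has action at most $C\gamma$. Then we follow the lift of $z_-^s$, $0\leq s\leq K$, at constant speed during a time $\gamma^{-1/2}$. By~\eqref{push}, this has action at most $C\gamma^{1/2}$. At the right end we do the same in reverse.

The result is a cycle $\widehat q$ with values in~$\cU$. Its loop of centers is homotopic to that of~$q$, by means of the maps $z\mapsto z^s$. Its period is $T+T'$, where $0\leq T'\leq C|I|+4\gamma^{-1/2}$, and its action satisfies
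\[
S(\widehat q)\leq S(q)-\tfrac34S(q,I)+C\gamma^{1/2}+C\la|I|\,.
\]
In particular $S(\widehat q)\leq C\la T$, because $\la T\geq1$. To restore the period, let $\widetilde q(t):=\widehat q((1+T'/T)t)$, which belongs to~$\cP$. This rescaling multiplies the kinetic term by $1+T'/T$ and decreases the potential term, so
\[
S_*\leq S(\widetilde q)\leq(1+T'/T)\,S(\widehat q)\leq S(\widehat q)+C\la T'\,.
\]
Using~\eqref{window} and $\la\leq\gamma$, we arrive at
\[
S_*\leq S(q)-\Big(\frac34-\frac{C\la}\gamma\Big)S(q,I)+C\gamma^{1/2}\,.
\]
It remains to choose $\gamma$ with $2C\gamma^{1/2}\leq\nu$ and then $\la$ with $C\la/\gamma\leq\frac14$, and to recall that $I\supset[t_0-1,t_0+1]$.
\end{proof}

\subsection*{Step 4: The minimizer is a metastable solution}

Set
\[
c_0:=\min\Big\{\de',\frac12,\frac{\de^2}{16C_1}\Big\}\,.
\]
Take any $\nu\leq\de^2/(8C_1)$, which will be fixed in Step~5, and let $\la$ be given by Lemma~\ref{L.surgery}. Choose $\eta\leq\min\{\la,\ep\}$ so small that~\eqref{upper} gives $S_*\leq\la T/2$. Since $L$ is $\eta$-dilute, we have $T\geq1/\la$ and $\rho\geq1/\la$.

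Suppose that $q\in\cP$ and $S(q)<S_*+c_0$. Then $S(q)\leq\la T$, so Lemma~\ref{L.surgery} and~\eqref{msup} give
\[
m(t)^2\leq C_1(2c_0+\nu)\leq\de^2/4\quad\text{for all }t\,.
\]
By Proposition~\ref{P.planar}, any cycle~$q'$ with $\sup_t\dist(q(t),q'(t))\leq c_0$ takes values in~$\cU$, and its centers stay within distance~$1$ of those of~$q$. As the points of $z(t)$ are far apart, the two loops of centers are homotopic. We have thus shown the following:
\begin{equation}\label{open}
\begin{gathered}
\text{if $q\in\cP$ and $S(q)<S_*+c_0$, then every cycle $q'$ of finite action}\\
\text{with $\textstyle\sup_t\dist(q(t),q'(t))\leq c_0$ belongs to $\cP$.}
\end{gathered}
\end{equation}

Let $(\Psi,A)$ be the configuration associated with a minimizer given by Lemma~\ref{L.exist}. By \eqref{ES}, \eqref{star} and~\eqref{open}, it minimizes the energy among all configurations at $\|\cdot\|_*$-distance at most~$c_0$. Consider now a continuous path of configurations that starts at $(\Psi,A)$ and whose energy stays below $\cE(\Psi,A)+c_0$. Dividing it into finitely many pieces of diameter at most~$c_0$ and applying~\eqref{open} successively, we see that all the corresponding cycles belong to~$\cP$. Hence the energy never drops below $\cE(\Psi,A)$. This proves the third item of the theorem.

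In particular, $(\Psi,A)$ is a weak solution to~\eqref{GL}. In Coulomb gauge on a unit ball, its $H^1$ norm is controlled by the energy in the ball, and
\[
\Delta\Psi=2iA\cdot\nabla\Psi+|A|^2\Psi+\ka^2(|\Psi|^2-1)\Psi\,,\qquad \Delta A=|\Psi|^2A-\Imag(\bar\Psi\nabla\Psi)\,.
\]
The right-hand sides lie in $L^{3/2}$, so $(\Psi,A)\in W^{2,3/2}_\loc\subset W^{1,3}_\loc$. They then lie in $L^p_\loc$ for all $p<3$, and the usual bootstrap applies. It shows that the solution is smooth, and that all its derivatives on the concentric ball of radius $1/2$ are bounded in terms of the energy in the unit ball. By the choice of gauge in Step~2, $(\Psi,A)$ is smooth on~$M$.

\begin{remark}
We have also proved that the braid traced by the centers cannot be changed without crossing the barrier~$c_0$. When $\Si=\RR^2$, the solution is not a ground state, because $S_*>0$ while $n$ straight vortices that are far apart have arbitrarily small action.
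\end{remark}

\subsection*{Step 5: The vortex set}

For the minimizer, Lemma~\ref{L.surgery} and~\eqref{msup} yield
\begin{equation}\label{small}
S(q,[t-1,t+1])\leq\nu\,,\qquad \dist(q(t),v_{z(t)})^2+\om(z(t))\leq C_1\nu
\end{equation}
for all~$t$. In particular, the energy in any horizontal slab of height~$2$ is at most $2nE_0+\nu$.

Consider any sequence of these minimizers with $\nu\to0$, where $\Si$, $T$ and~$L$ are allowed to vary. Lift them to~$\RR^3$, and translate an arbitrarily chosen point of each of them to the origin. By the estimates of Step~4, a subsequence converges smoothly, in Coulomb gauge, on the ball of radius~$1/2$. The first bound in~\eqref{small} shows that the limit satisfies $(\pd_t-iA_3)\Psi=0$ and $B_1=B_2=0$, so it is gauge equivalent to a configuration independent of~$t$.

By the second bound, $d(z(0))\to\infty$. Therefore, along a subsequence and in suitable gauges, $v_{z(0)}$ converges on the unit disk either to the vacuum $(1,0)$ or to a single vortex $(\psi_y,a_y)$. The first case occurs when the point of $Y(z(0))$ closest to the origin escapes to infinity, and the second when it tends to~$y$. Arguing as in Lemma~\ref{L.lsc}, we infer from~\eqref{small} that the slice $t=0$ of the limit is gauge equivalent to this configuration on the disk of radius~$1/2$. The gauge transformation is smooth because it relates two smooth connections. In conclusion, after smooth gauge transformations, the solutions converge smoothly near the origin to the vacuum or to the vertical vortex through~$y$.

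The function $\psi_y$ vanishes only at~$y$, where it has a nondegenerate zero of degree one. Since the sequence and the points were arbitrary, it follows that, for small~$\nu$, the section $\Psi(\cdot,t)$ has exactly $n$ zeros $\widehat z_j(t)$ for every~$t$, all of them nondegenerate and of degree one. By the implicit function theorem they depend smoothly on~$t$, and
\[
\sup_{j,t}\Big(|\widehat z_j(t)-z_j(t)|+\Big|\frac{d\widehat z_j}{dt}(t)\Big|\Big)\to0\qquad\text{as }\nu\to0\,,
\]
uniformly in $\Si$, $T$ and~$L$. Likewise, $|\Psi|/f(r)\to1$ uniformly; near the zeros, this follows from the convergence of the first derivatives and from $f'(0)>0$. Thus, if $\nu$ is small enough in terms of $\ep$, $\ka$ and~$n$, the set $Z_\Psi$ is an $\ep$-dilute braid, it is homotopic to the loop of centers and hence isotopic to~$L$, and the second item of the statement holds. Theorem~\ref{T.main} is proved.

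\section{Proof of Proposition~\ref{P.planar}}\label{S.planar}

We use the following known properties of the vortex of degree one (see~\cite{Plohr,JT} and the summaries in \cite[Section~2]{GS00} and \cite[Section~1]{GS06}). It is a smooth solution to the planar equations. The profiles $f$ and~$\beta$ increase from $0$ to~$1$, with $f',\beta'>0$ on $(0,\infty)$ and $f'(0)>0$. The functions $1-f$ and $f'$ decay with any exponential rate smaller than $\min\{\sqrt2\ka,2\}$, while $1-\beta$ and $b_0$ decay with any rate smaller than~$1$. Since $\ka>1/\sqrt2$, we can fix $p\in(1,\frac65)$ such that
\begin{equation}\label{decay}
1-f^2+|f'|\leq Ce^{-pr}\,,\qquad |\nabla_{a_0}\psi_0|+|b_0|\leq Ce^{-9r/10}\,.
\end{equation}
It is the inequality $p>1$ that makes the magnetic repulsion dominate all the other interactions.

The current $J_0:=\Imag(\bar\psi_0\nabla_{a_0}\psi_0)=f^2Q_0$ satisfies $J_0=(\pd_2b_0,-\pd_1b_0)$. Hence $b_0=\beta'/r$ is positive and strictly decreasing in~$r$. Taking the curl of this equation, we obtain
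\begin{equation}\label{mu}
\mu_0:=(1-\Delta)b_0=(1-f^2)b_0+\frac{2ff'(1-\beta)}r\,,\qquad 0<\mu_0\leq Ce^{-pr}\,.
\end{equation}
The function $h_0:=\zeta*b_0$ is radial and decays exponentially, together with its derivatives. Since $\zeta$ is a superposition of characteristic functions of disks centered at the origin, $h_0$ attains its maximum only at the origin. Furthermore, $\Delta h_0(0)=-\int\nabla\zeta\cdot\nabla b_0<0$, so
\begin{equation}\label{hess}
\nabla^2h_0(0)=-c_2\,\mathrm{Id}\,,\qquad c_2>0\,.
\end{equation}

In what follows we write $v_z=(\psi,a)$, $d:=d(z)$ and $r_y:=|x-y|$. All sums and products run over $Y(z)$. The next two lemmas are versions of the estimates in~\cite{GS06}. We include their proofs because we need them on tori as well, and with the side conditions~\eqref{center}.

\begin{lemma}\label{L.inter}
If $d$ is large enough, then
\[
C^{-1}\om(z)\leq V(v_z)\leq C\om(z)\,,\qquad \|E'(v_z)\|\leq Ce^{-3d/4}\,.
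\]
\end{lemma}

\begin{proof}
Let $D_y:=\nabla_{a_y}\psi_y$. Then $\nabla_a\psi=\sum_yD_y\prod_{y'\neq y}\psi_{y'}$ and $\bar\psi_yD_y=f_y\nabla f_y+iJ_y$, so
\[
|\nabla_a\psi|^2=\sum_y|D_y|^2\prod_{y'\neq y}f_{y'}^2+\sum_{y\neq y'}\big(f_yf_{y'}\nabla f_y\cdot\nabla f_{y'}+J_y\cdot J_{y'}\big)\prod_{y''\neq y,y'}f_{y''}^2\,.
\]
Any product of factors $f_y^2$ differs from~$1$ by at most the sum of the corresponding terms $1-f_y^2$, and
\begin{equation}\label{prod}
\Big|1-|\psi|^2-\sum_y(1-f_y^2)\Big|\leq\sum_{y\neq y'}(1-f_y^2)(1-f_{y'}^2)\,.
\end{equation}
By~\eqref{decay}, the energy density of~$v_z$ minus the sum of those of the individual vortices is therefore
\[
\frac12\sum_{y\neq y'}(b_yb_{y'}+J_y\cdot J_{y'})+\mathcal R\,,
\]
where
\[
|\mathcal R|\leq C\sum_{y\neq y'}e^{-p(r_y+r_{y'})}+C\sum_{y,y',y''\text{ distinct}}e^{-\frac9{10}(r_y+r_{y'}+r_{y''})}\,.
\]
Here $r_y+r_{y'}\geq d$ and $r_y+r_{y'}+r_{y''}\geq3d/2$. Moreover, for any fixed $c>0$, the function $\sum_ye^{-cr_y}$ is bounded in $L^1(\Si)\cap L^\infty(\Si)$, uniformly in $z$ and~$\Si$. Fixing $p'\in(1,p)$, we deduce that $\int_\Si|\mathcal R|\leq Ce^{-p'd}$.

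Let $y_j\in\RR^2$ be a lift of~$z_j$. Unfolding the integral of the main term, we get
\[
V(v_z)=\frac12\sum_{j=1}^n\sum_{y\neq y_j}w(y-y_j)+O(e^{-p'd})\,,
\]
with
\[
w(y):=\int_{\RR^2}(b_0b_y+\nabla b_0\cdot\nabla b_y)=\int_{\RR^2}b_0\,\mu_y=(\mathcal K*\mu_0*\mu_0)(y)\,.
\]
Here $\mathcal K$ is the fundamental solution of $1-\Delta$, which is positive and comparable to $r^{-1/2}e^{-r}$ for $r\geq1$. By~\eqref{mu}, the function $\mu_0*\mu_0$ is positive and $O(e^{-p'r})$. Hence $w(y)$ is comparable to $|y|^{-1/2}e^{-|y|}$ for $|y|\geq1$. Since at most $Ck^2$ points of $Y(z)$ lie within distance $kd$ of~$y_j$, the double sum is comparable to~$\om(z)$. This proves the first estimate.

For the second one, the equations satisfied by each vortex give
\begin{align*}
\nabla_a\cdot\nabla_a\psi+\ka^2(1-|\psi|^2)\psi&=\sum_{y\neq y'}D_y\cdot D_{y'}\prod_{y''\neq y,y'}\psi_{y''}\\
&\qquad+\ka^2\psi\Big(1-|\psi|^2-\sum_y(1-f_y^2)\Big)\,,\\
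\curl\curl a-\Imag(\bar\psi\nabla_a\psi)&=\sum_yJ_y\Big(1-\prod_{y'\neq y}f_{y'}^2\Big)\,.
\end{align*}
By \eqref{decay} and~\eqref{prod}, both expressions are bounded by $C\sum_{y\neq y'}e^{-\frac9{10}(r_y+r_{y'})}$, whose $L^2$ norm is at most $Ce^{-3d/4}$.
\end{proof}

For $\xi=(\phi,\al)\in H^1$, consider the Hessian of~$E$ at $(\psi,a)$ plus a gauge fixing term,
\[
\cQ(\xi):=E''(\psi,a)[\xi,\xi]+\|\Div\al-\Imag(\bar\psi\phi)\|^2\,.
\]
An integration by parts shows that
\begin{multline}\label{Q}
\cQ(\xi)=\int_\Si\Big(|\nabla_a\phi|^2+|\nabla\al|^2+|\psi|^2|\al|^2+(\Imag\bar\psi\phi)^2+2\ka^2(\Real\bar\psi\phi)^2\\
-\ka^2(1-|\psi|^2)|\phi|^2+4\al\cdot\Imag(\phi\,\overline{\nabla_a\psi})\Big)\,.
\end{multline}
We also set $\ell_y(\xi):=\nabla(\zeta*\curl\al)(y)$, which is a bounded linear map on~$L^2$.

\begin{lemma}\label{L.coer}
If $d$ is large enough, the form $\cQ$ associated with~$v_z$ satisfies
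\[
\cQ(\xi)+\sum_{j=1}^n|\ell_{z_j}(\xi)|^2\geq C^{-1}\|\xi\|_{H^1}^2\quad\text{for all }\xi\in H^1\,.
\]
\end{lemma}

\begin{proof}
Let $\cQ_0$ be the form associated with the single vortex $(\psi_0,a_0)$ in~$\RR^2$. Gustafson and Sigal \cite[Theorem~1 and Section~5]{GS00} proved that, for every~$\ka$, the translation modes
\[
\tau_k:=\big(e_k\cdot\nabla_{a_0}\psi_0,\ b_0\,e_k^\perp\big)\,,\qquad k=1,2\,,
\]
lie in the kernel of~$\cQ_0$, and that $\cQ_0(\xi')\geq C^{-1}\|\xi'\|^2$ whenever $\xi'$ is $L^2$-orthogonal to $\tau_1$ and~$\tau_2$. Decompose $\xi=s_1\tau_1+s_2\tau_2+\xi'$ accordingly. Since $\curl(b_0e_k^\perp)=\pd_kb_0$, Equation~\eqref{hess} gives $\ell_0(\tau_k)=-c_2e_k$. Hence $|s_1|+|s_2|\leq C(|\ell_0(\xi)|+\|\xi'\|)$, and $\cQ_0(\xi)+|\ell_0(\xi)|^2$ controls $\|\xi\|^2$. By~\eqref{Q} we also have $\cQ_0(\xi)\geq\|\xi\|_{H^1}^2-C\|\xi\|^2$, so
\begin{equation}\label{one}
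\cQ_0(\xi)+|\ell_0(\xi)|^2\geq C^{-1}\|\xi\|_{H^1}^2\,.
\end{equation}

We now use a standard localization argument. Take smooth functions on~$\Si$ with $\chi_0^2+\dots+\chi_n^2=1$ and $|\nabla\chi_j|\leq C/d$, such that, for $j\geq1$, $\chi_j$ equals~$1$ on the disk of center~$z_j$ and radius $d/4$ and is supported in the concentric disk of radius~$d/3$. It follows from~\eqref{Q} that
\[
\cQ(\xi)\geq\sum_{j=0}^n\cQ(\chi_j\xi)-Cd^{-2}\|\xi\|^2\,,\qquad \sum_{j=0}^n\|\chi_j\xi\|_{H^1}^2\geq\|\xi\|_{H^1}^2\,.
\]
On the support of $\chi_j$ with $j\geq1$, and in a suitable gauge, the functions $\psi$, $a$ and $\nabla_a\psi$ differ by $O(e^{-d/2})$ from those of the vortex centered at~$z_j$. Moreover, $\ell_{z_j}(\chi_j\xi)=\ell_{z_j}(\xi)$. Therefore~\eqref{one} yields
\[
\cQ(\chi_j\xi)+|\ell_{z_j}(\xi)|^2\geq C^{-1}\|\chi_j\xi\|_{H^1}^2
\]
for large~$d$. On the support of~$\chi_0$, the functions $1-|\psi|^2$ and $\nabla_a\psi$ are $O(e^{-d/5})$, so~\eqref{Q} gives $\cQ(\chi_0\xi)\geq\frac12\|\chi_0\xi\|_{H^1}^2$. The lemma follows by adding these inequalities.
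\end{proof}

We are now ready to prove the proposition, starting with the first two items. Since $h_{v_z}=\sum_yh_0(\cdot-y)$ and $\nabla h_0(0)=0$, the first condition in~\eqref{center} reads $F_u(z)=0$, where
\[
F_u(z)_j:=\nabla h_u(z_j)-\sum_{y\neq y_j}\nabla h_0(y_j-y)\,,\qquad 1\leq j\leq n\,.
\]
Fix $r_0\in(0,1)$ such that $|\nabla^2h_0+c_2\mathrm{Id}|\leq c_2/4$ on the disk of radius~$r_0$. Let $u\in\cU$ have center~$z$, and suppose that $\dist(u,u')\leq\de'\leq\de$. Let $W$ be the set of $n$-tuples $z'$ with $\max_j|z_j'-z_j|\leq r_0$.

By~\eqref{hu}, we have $\|h_{u'}-h_{v_z}\|_{C^2}\leq C\de$. If $\de$ is small, and hence $d$ is large, the differential of $F_{u'}$ on~$W$ then differs from $-c_2\mathrm{Id}$ by at most $c_2/2$. Thus the map $z'\mapsto z'+c_2^{-1}F_{u'}(z')$ is $\frac12$-Lipschitz on~$W$. In addition,
\[
|F_{u'}(z)|=|F_{u'}(z)-F_u(z)|\leq C\dist(u,u')\,.
\]
By the contraction principle, $F_{u'}$ has exactly one zero $z'$ in~$W$, and $|z'-z|\leq C\dist(u,u')$. Using~\eqref{lift}, we also get
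\[
\big|\dist(u',v_{z'})+\om(z')^{1/2}-m(u)\big|\leq C\dist(u,u')\,.
\]
This proves the second item, provided that $\de'$ is small compared with~$\de$.

Suppose next that $z''$ is any center of~$u'$. Then $\dist(v_z,v_{z''})\leq3\de$, so $h_{v_{z''}}(z_j)\geq h_0(0)-C\de$ for all~$j$. Since $\sup_{|x|\geq r_0}h_0(x)<h_0(0)$ and $d(z'')$ is large, for small~$\de$ there must be a point of~$z''$ within distance $r_0$ of each~$z_j$. Hence $z''\in W$ after relabeling, and $z''=z'$. Taking $u'=u$, we see that the center is unique, and the first item follows.

Finally, we prove the third item. By Lemma~\ref{L.lsc}, we have $u\sim v_z+\xi$, where $\xi=(\phi,\al)$ and $\|\xi\|=\dist(u,v_z)\leq\de$. As the norm of $\xi$ cannot be decreased by a gauge transformation, its first variation vanishes, which means that
\[
\Div\al=\Imag(\bar\psi\phi)\,.
\]
The energy is finite, so $\curl\al\in L^2$, and hence $\al\in H^1$. Likewise, the conditions $1-|\psi+\phi|^2\in L^2$, $|\psi|\leq1$ and $\phi\in L^2$ imply that $\phi\in L^4$. Consequently,
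\[
\nabla_a\phi=\nabla_{a+\al}(\psi+\phi)-\nabla_a\psi+i\al(\psi+\phi)\in L^2\,,
\]
and $\xi\in H^1$. The first condition in~\eqref{center} says that $\ell_{z_j}(\xi)=0$ for all~$j$. This is linear in~$\xi$, so $v_z+s\xi$ belongs to~$\cU$ and has center~$z$ for all $s\in[0,1]$.

Ladyzhenskaya's inequality, applied to~$|\xi|$, gives $\|\xi\|_{L^4}^2\leq C\|\xi\|\,\|\xi\|_{H^1}$, with a constant that is uniform for $\rho\geq1$. The terms of $E(v_z+\xi)$ that are cubic or quartic in~$\xi$ are therefore bounded by
\[
C\big(\|\xi\|_{H^1}\|\xi\|_{L^4}^2+\|\xi\|_{L^4}^4\big)\leq C\de\,\|\xi\|_{H^1}^2\,.
\]
It is thanks to this two-dimensional estimate that smallness in $L^2$ is sufficient. Since the gauge fixing term in $\cQ(\xi)$ vanishes, we obtain
\[
V(v_z+s\xi)=V(v_z)+s\langle E'(v_z),\xi\rangle+\frac{s^2}2\cQ(\xi)+O\big(\de s^2\|\xi\|_{H^1}^2\big)\,.
\]
By Lemma~\ref{L.inter}, $V(v_z)$ is comparable to~$\om(z)$. By Lemma~\ref{L.coer} and~\eqref{Q}, $\cQ(\xi)$ is comparable to $\|\xi\|_{H^1}^2$. The linear term is bounded by
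\[
Ce^{-3d/4}s\|\xi\|\leq Ce^{-d/8}\big(e^{-5d/4}+s^2\|\xi\|^2\big)\,,
\]
which is negligible with respect to $\om(z)+s^2\|\xi\|_{H^1}^2$ when $d$ is large. Taking $\de$ small enough, the third item follows, and so does Proposition~\ref{P.planar}.

\section{Proof of the corollaries}\label{S.cor}

Throughout this section, $\eta<1$ is the constant given by Theorem~\ref{T.main} for $\ep=1/2$.

\begin{proof}[Proof of Corollary~\ref{C.braids}]
Place $n$ points in a row, at distance $1/\eta$ from their neighbors. Perform each letter of the word, during a time $T/N$, by rotating two adjacent points half a turn about their midpoint. The points remain at a distance at least $1/\eta$ from each other, and each of the two moving points travels a length $\pi/(2\eta)$. If $T/N\geq2\eta^{-2}$, this can be done smoothly with speed at most~$\eta$. The resulting braid lies over a disk of diameter $(n-1)/\eta$, so it is $\eta$-dilute in the plane and in any torus with $\rho\geq n/\eta$. The first part of the statement follows from Theorem~\ref{T.main} with $T_0:=\max\{2\eta^{-2},n/\eta\}$.

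For the second part, let $\sigma_1,\dots,\sigma_{n-1}$ be the standard generators, and let $\Theta_n$ be the full twist, which has length $n(n-1)$. Consider the pure braids $w\,\Theta_n$, where $w$ is any of the $2^k$ positive words with $k$ letters in $\sigma_1^2$ and~$\sigma_2^2$. They have length $2k+n(n-1)$, and they are not split because any two strands have positive linking number.

Once its strands are labeled, the isotopy class of such a braid determines a conjugacy class in the pure braid group. Deleting all but the first three strands, we obtain the conjugacy class of $w\,\Theta_3$. The pure braid group on three strands is the direct product of the free group on $\sigma_1^2,\sigma_2^2$ and the center, which is generated by~$\Theta_3$ (see e.g.~\cite{KT}). Hence this class determines $w$ up to a cyclic permutation. We thus have at least $2^k/(k\,n!)$ isotopy classes, and all of them are realized as soon as $T\geq T_0(2k+n(n-1))$. It suffices to take the largest such~$k$.
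\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.stable}]
Identify $\RR^2$ with the complex plane. The double helix $\pm\eta^{-1}e^{i\eta^2t}$ is a non-split $\eta$-dilute braid of period $T_k:=2\pi k\eta^{-2}$ for every integer $k\geq1$. Let $(\Psi_k,A_k)$ be the solution given by Theorem~\ref{T.main}, let $z_1^k(t)$ and $z_2^k(t)$ be its strands, and let $\vartheta_k(t)$ be a continuous argument of $z_1^k-z_2^k$. The function $\vartheta_k(t)-\eta^2t$ is periodic. After a translation, we can assume that it attains its minimum at $t=0$ and that $z_1^k(0)=0$. Then
\begin{equation}\label{wind}
\vartheta_k(t)-\vartheta_k(0)\geq\eta^2t\quad\text{for all }t\,,
\end{equation}
and $\dot\vartheta_k(0)=\eta^2$. The strands have slope at most~$1/2$, so $|\dot\vartheta_k|\leq1/|z_1^k-z_2^k|$, and therefore $|z_2^k(0)|\leq\eta^{-2}$. Along a subsequence, the strands converge locally uniformly to two Lipschitz graphs. These are at a horizontal distance at least~$2$ from each other and satisfy~\eqref{wind}, so they wind around each other infinitely many times.

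By Steps 4 and~5 of Section~\ref{S.proof}, the energy in any slab of height~$2$, the derivatives of $\curl A_k$ and the covariant derivatives of~$\Psi_k$ are bounded uniformly in~$k$. In the radial gauge, a subsequence then converges smoothly on compact sets to a solution in~$\RR^3$ with linear energy growth. The limit inherits the bounds $\frac12f(r)\leq|\Psi|\leq\frac32f(r)$, where $r$ is the horizontal distance to the two limit graphs. Thus its zero set consists exactly of these graphs, which are smooth because the zeros are nondegenerate. Lastly, any compactly supported perturbation fits within one period when $k$ is large. The second variation at $(\Psi_k,A_k)$ is nonnegative on it, and this property passes to the limit.
\end{proof}

\begin{remark}\label{R.sharp}
Let $\ka=1/\sqrt2$, and let $(\Psi,A)$ be any smooth solution of finite energy on $M=\RR^2\times(\RR/T\ZZ)$. The Pohozaev identity associated with horizontal dilations is
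\[
\int_M\Big(|(\pd_t-iA_3)\Psi|^2+\frac14(1-|\Psi|^2)^2-B_3^2\Big)=0\,.
\]
On the other hand, at this value of~$\ka$, every solution in~$\RR^3$ with linear energy growth satisfies $|B|\leq\frac12(1-|\Psi|^2)$ \cite[Section~4.2]{DHP}. Hence $(\pd_t-iA_3)\Psi=0$, and $Z_\Psi$ is a union of vertical lines. The entangled states of Theorem~\ref{T.main} thus exist in~$\RR^3$ for all $\ka>1/\sqrt2$ and disappear at the critical coupling.
\end{remark}

\end{document}
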